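\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}
\newcommand{\E}{\mathbb E}
\newcommand{\Lin}{\mathcal L}
\newcommand{\Proj}{\mathsf P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sign}{sign}

\title{Bayes-Optimal Halfspaces on the Hypercube\\ in Quasi-Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study classification when the design is uniform on $\{-1,1\}^d$ and the Bayes classifier is a halfspace.
We give an algorithm that finds a halfspace with excess risk $\eps$ in time $d^{\,{\rm polylog}(1/\eps)}$, with no assumption on the noise level.
The best earlier bound known to us, even for Massart noise, is $d^{\tilde O(1/\eps^2)}$.
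Quasi-polynomial time is necessary for statistical query algorithms.
For Gaussian design our algorithm takes time $(d/\eps)^{O(\log(1/\eps))}$, which removes an exponential factor from the known bound.
\end{abstract}

\noindent{\bf Keywords:} halfspaces, Massart noise, Tsybakov noise, confidence bands, plug-in classifiers.

\section{Introduction}

Let $(X,Y)$ take values in $\mathbb R^d\times\{-1,1\}$, let $\Pi$ be the law of $X$, and put $\eta(x):=\E(Y|X=x)$.
A classifier $f$ has risk $R(f):=\Pr(Y\neq f(X))$, and the smallest possible risk $R^*$ is attained by $\sign\eta$.
A {\it halfspace} is a classifier of the form $\sign(w_0+w\cdot x)$.
Suppose that some halfspace attains $R^*$.
How long does it take to find a classifier with $R(f)\le R^*+\eps$?
A sample of size $O(d/\eps^2)$ is enough, so the difficulty is computational.
The question is usually asked under {\it Massart's condition} $|\eta|\ge h>0$, or under {\it Tsybakov's condition}
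\begin{equation}\label{tsy}
\Pi(|\eta|\le t)\le Bt^\gamma\qquad\text{for all }t>0.
\end{equation}
The case with no lower bound on $|\eta|$ is known as general Massart noise.

If $\Pi$ is arbitrary, one can efficiently bring the risk down to the largest flipping probability \cite{DGT}, but approaching $R^*$ is hard \cite{CKMY,DK,DKMR}.
Positive results therefore restrict the design.
For halfspaces through the origin and isotropic log-concave $\Pi$, polynomial time algorithms are known under both noise conditions \cite{ABHU,DKTZa,DKKTZa,ZL}.
For Gaussian $\Pi$ and general Massart noise, Diakonikolas, Kane, Kontonis, Tzamos and Zarifis \cite{DKKTZb} obtained the running time $2^{{\rm poly}(1/\eps)}d^{O(\log(1/\eps))}$, together with a statistical query lower bound $d^{\Omega(\log(1/\eps))}$.
See \cite{DIKL} for recent work in the Gaussian setting.

These algorithms rely on bounds for the densities of low-dimensional projections of $X$.
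They do not cover the uniform distribution on $\{-1,1\}^d$, where $w\cdot X$ has atoms and gaps at many scales.
To our knowledge, the fastest method for this design is agnostic polynomial regression \cite{KKMS,DGJSV}, which takes time $d^{\tilde O(1/\eps^2)}$, and nothing better is known even under Massart's condition with constant $h$.
Guarantees of the form $O(R^*)+\eps$ do not help, since $R^*$ can be a constant.
It has thus been open whether the problem on the cube requires time exponential in a power of $1/\eps$.

We show that it does not.
On the cube, excess risk $\eps$ is reached in time $d^{O(\log^4(1/\eps))}$ under Massart's or Tsybakov's condition, and in time $d^{O(\log^{12}(1/\eps))}$ with no noise condition at all.
For Gaussian design the time is $(d/\eps)^{O(\log(1/\eps))}$.
When $d\ge1/\eps$, this matches the lower bound of \cite{DKKTZb} up to the constant in the exponent.

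The algorithm resembles the scheme that Minsker \cite{M} developed for nonparametric active learning.
There, an $L_2$ error bound is converted into a confidence band by a comparison of norms.
Labels are then requested only in the {\it active set}, where the band contains zero, and they produce a narrower band.
In our problem $\eta$ has no regularity, so we build the bands around the affine function that defines the Bayes classifier.
The new ingredient is a way of halving such a band that needs no density bound on the active set.

Section \ref{prelim} fixes notation, outlines the algorithm and collects the inequalities we use.
Section \ref{main} contains the lower and upper bounds.
Two auxiliary results are proved in the appendices.

\section{Preliminaries}\label{prelim}

From now on $d\ge2$, and $\Pi$ is either uniform on $\{-1,1\}^d$ (``the cube'') or standard Gaussian on $\mathbb R^d$.
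We write $\|\cdot\|_\nu$ for the $L_\nu(\Pi)$ norm, $\|\cdot\|:=\|\cdot\|_2$, and $|\cdot|$ for the Euclidean norm of a vector or tensor.
The indicator of a set $A$ is $I_A$, and $\sign 0:=1$.
The letters $c,C$ denote positive absolute constants that may change from line to line.
Running time counts arithmetic operations and random draws, with eigenvectors computed at polynomial cost.

Let $\Lin$ be the space of affine functions, and let $\Proj$ be the orthogonal projection onto $\Lin$ in $L_2(\Pi)$.
For $a\in\Lin$, the norm $\|a\|$ equals the Euclidean norm of its $d+1$ coefficients.

\begin{assumption}\label{bayes}
There is a halfspace $f^*$ such that $\eta f^*\ge0$.
\end{assumption}

The excess risk of the plug-in classifier $\sign a$ is
$$
\mathcal E(a):=R(\sign a)-R^*=\E\big[|\eta|\,I\{\eta\sign a<0\}\big].
$$

We need the expansion of a plane wave in orthogonal polynomials.
On the cube, let $H_m(x)$ be the tensor of order $m$ with entries $x_{i_1}\cdots x_{i_m}/\sqrt{m!}$ for distinct indices, and $0$ otherwise.
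In the Gaussian case, let $H_m$ be the $m$-th Hermite tensor divided by $\sqrt{m!}$.
In both cases $\|\langle S,H_m\rangle\|\le|S|$ for every tensor $S$.
By duality, for every complex function $G$,
\begin{equation}\label{bessel}
|\E[GH_m]|\le\|G\|.
\end{equation}
Moreover,
\begin{equation}\label{wave}
e^{i\xi\cdot x}=\beta(\xi)\sum_{m\ge0}\frac{i^m}{\sqrt{m!}}\langle H_m(x),z^{\otimes m}\rangle .
\end{equation}
In the Gaussian case this is the Hermite generating function, with $z=\xi$ and $\beta(\xi)=e^{-|\xi|^2/2}$.
On the cube it holds for $\max_j|\xi_j|<\pi/2$, with $z_j=\tan\xi_j$ and $\beta(\xi)=\prod_j\cos\xi_j$, as one sees by expanding $\prod_j(\cos\xi_j+ix_j\sin\xi_j)$.

\subsection{Learning algorithm}

Let $s\in\Lin$ be a suitable multiple of a function whose sign agrees with $f^*$ outside a very small set.
Suppose we hold $a\in\Lin$ with $\|s-a\|\le1$.
Then $a-L\le s\le a+L$ outside a set of measure $4e^{-L^2/2}$.
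This is our confidence band, and $A=\{|a|\le L\}$ is its active set.
One iteration uses labels from active sets to halve $\|s-a\|$, after which we double both $s$ and $a$.

The iteration first looks for a squared polynomial weight on one half of $A$ under which the labels correlate negatively with $a$.
Such a weight gives a step towards $s$.
This part is taken from \cite{DKTZb,DKKTZb}, and localization to a slab goes back to \cite{BBZ,ABL}.

If there is no such weight, we show that $\eta a$, restricted to either half of $A$, nearly vanishes where $s-a$ lies in a certain half-line.
The Fourier transform of a function that vanishes on a half-line cannot decay at a Gaussian rate.
Hence the labels correlate with a wave $e^{it(s-a)}$ of high frequency $t$.
By (\ref{wave}), the direction of this wave is visible in a moment tensor of order $O(t^2)$.
We extract it by random contractions, a device related to the rounding method of Barak, Kelner and Steurer \cite{BKS}.
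Moment tensors on a slab also appear in \cite{DKKTZb}, where they supply a subspace that correlates with the unknown direction.
Here they give the direction itself, up to a small constant error.

Each iteration succeeds with a small but controlled probability.
We repeat the whole procedure many times and choose the final classifier by validation.

\subsection{Comparison inequalities}

\begin{proposition}
Let $b\in\Lin$ with $\|b\|\le1$, and let $p$ be a polynomial of degree at most $k$.
For $\lambda\in\mathbb R$, $L>0$ and $\nu\ge2$,
\begin{align}
&\E e^{\lambda b}\le2e^{\lambda^2/2},\qquad \Pi(|b|\ge L)\le4e^{-L^2/2},\label{subg}\\
&\|p\|_\nu\le(\nu-1)^{k/2}\|p\|.\label{hyper}
\end{align}
\end{proposition}
\begin{proof}
If $b=b_0+v\cdot x$, then $\E e^{\lambda b}\le\exp(\lambda b_0+\lambda^2|v|^2/2)$, and $\lambda b_0\le(1+\lambda^2b_0^2)/2$.
The tail bound follows by Markov's inequality.
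Inequality (\ref{hyper}) is hypercontractivity \cite[Chapters 9 and 11]{OD}.
\end{proof}

For $0<\delta\le1/3$ put
$$
\kappa(\delta):=\exp\big(-C_0\log^3(1/\delta)\big)\ \text{ on the cube},\qquad
\kappa(\delta):=\delta^2/8\ \text{ in the Gaussian case}.
$$
Here $C_0$ comes from the main structural theorem of De, Diakonikolas, Feldman and Servedio, which we quote in contrapositive form.

\begin{theorem}[\cite{DDFS}]\label{chow}
There is an absolute constant $C_0$ with the following property.
If $f$ is a halfspace on the cube, $g:\{-1,1\}^d\to[-1,1]$ and $\E|f-g|\ge\delta$, then $\|\Proj(f-g)\|\ge\kappa(\delta)$.
\end{theorem}

\begin{proposition}\label{margin}
For either design, every halfspace $f$ and every $\delta\le1/3$, there is $\ell\in\Lin$ with $\|\ell\|\le1$ such that
$$
\E[\varphi f\ell]\ge\kappa(\delta)\quad\text{whenever }0\le\varphi\le1\text{ and }\E\varphi\ge\delta .
$$
In particular, $\Pi(f\ell<\kappa(\delta))<\delta$.
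\end{proposition}
\begin{proof}
On the cube, the functions $\Proj(\varphi f)$ form a compact convex set.
By Theorem \ref{chow} with $g=(1-\varphi)f$, each has norm at least $\kappa(\delta)$.
Normalizing the element of smallest norm gives $\ell$.

In the Gaussian case write $f=\sign\ell$ with $\ell=w_0+w\cdot x$ and $\|\ell\|=1$.
We claim that $\Pi(|\ell|\le t)\le2t$ for $t\le1/4$.
This is clear if $w=0$ or $|w|\ge1/2$.
Otherwise $|y-w_0|\ge1/2$ for $|y|\le1/4$, and the density of $\ell$ at such $y$ is at most $2\sup_{r>0}re^{-r^2/2}/\sqrt{2\pi}<1$.
Therefore $\E[\varphi|\ell|]\ge(\delta/4)(\delta-\delta/2)$.

If the last assertion failed, $\varphi=I\{f\ell<\kappa(\delta)\}$ would contradict the first.
\end{proof}

\section{Main results}\label{main}

We first explain why polynomial time should not be expected, and then prove the quasi-polynomial upper bounds.

\subsection{Lower bounds for the running time}

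A {\it statistical query} of tolerance $\tau$ is a function $\phi(x,y)\in[-1,1]$.
It may be answered by any number within $\tau$ of $\E\phi(X,Y)$.
A lower bound of the order below is due to Chen, Koehler, Moitra and Yau \cite{CKMY}, who used a construction of Feldman \cite{F}.
We include a short proof for the uniform design.

\begin{theorem}\label{lower}
Let $\eps$ be small enough and $d\ge\log^3(1/\eps)$.
Suppose that an algorithm makes $Q$ queries of tolerance $\tau$ and, with probability at least $2/3$, attains excess risk $\eps$ for every distribution on the cube satisfying Assumption \ref{bayes} and $|\eta|\ge1/6$.
Then $Q/\tau^2\ge d^{\,c\log(1/\eps)}$.
\end{theorem}
\begin{proof}
Put $n=\lfloor d/2\rfloor$ and $r=\lfloor\log_4(1/(8\eps))\rfloor$.
For $j\le n$, let $\psi_j(x)=1$ if $x_{2j-1}=x_{2j}=1$, and $\psi_j(x)=-1/3$ otherwise.
These variables are independent and centered.
For $V\subset\{1,\dots,n\}$ of size $r$ define
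$$
\Psi_V:=\prod_{j\in V}\psi_j,\qquad\eta_V:=\tfrac12\Psi_V-\tfrac14 .
$$
The $\Psi_V$ are orthogonal and have norm at most $1$.
We have $\eta_V=1/4$ on a subcube of measure $4^{-r}$, and $\eta_V\le-7/36$ elsewhere.
So $|\eta_V|\ge1/6$, the Bayes classifier is a conjunction and hence a halfspace, and $R^*=3/8-4^{-r}/4\le3/8-2\eps$.
Any classifier satisfies
$$
R(f)=\tfrac12+\tfrac18\E f-\tfrac14\E[\Psi_Vf]\ge\tfrac38-\tfrac14\E[\Psi_Vf].
$$
Excess risk at most $\eps$ therefore forces $\E[\Psi_Vf]\ge4\eps$.
By Bessel's inequality, a fixed $f$ achieves this for at most $1/(16\eps^2)$ sets $V$.

Answer each query by its expectation under $\eta\equiv-1/4$ whenever this is allowed.
The error of that answer is $\frac12|\E[\Psi_V\phi_1]|$, where $\phi_1(x)=(\phi(x,1)-\phi(x,-1))/2$.
It exceeds $\tau$ for at most $1/(4\tau^2)$ sets $V$.
Averaging over $V$ and over the randomness of the algorithm gives
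$$
\frac23\binom nr\le\frac{Q}{4\tau^2}+\frac1{16\eps^2}.
$$
For small $\eps$ we have $\binom nr\ge(n/r)^r\ge d^{r/2}\ge\eps^{-2}$, and the claim follows.
\end{proof}

\noindent{\bf Remark.}
The same distributions give evidence against all polynomial time algorithms.
Let $U$ be uniform on $\{-1,1\}^n$ and $\E(Y'|U)=\frac23\prod_{j\in V}U_j$.
If $U_j=1$, set $(X_{2j-1},X_{2j})=(1,1)$ with probability $1/2$.
In all remaining cases choose this pair uniformly among the other three values.
Then $X$ is uniform and $\E(U_j|X)=\psi_j(X)$.
Replacing $Y'$ by $-1$ with probability $1/4$ produces $\eta_V$, while purely random labels produce $\eta\equiv-1/4$.
A ${\rm poly}(d/\eps)$ learner would thus distinguish noisy parities of $\log n$ variables from random labels in polynomial time.

\subsection{Upper bounds for the excess risk}

The algorithm has one parameter $L\ge2$, the half-width of the band.
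With an absolute constant $K\ge2$ fixed below, put
\begin{equation}\label{param}
\begin{gathered}
T:=KL,\qquad k:=\lceil100T^2\rceil,\qquad\rho:=e^{-T^2},\qquad\delta:=e^{-8k},\\
\mu:=\rho\,9^{-k}/16,\qquad J:=\lfloor4/(\mu\rho)\rfloor+1,\qquad M:=\lceil\log_2(L/\kappa(\delta))\rceil .
\end{gathered}
\end{equation}
Let $q:=d$ on the cube and $q:=2$ in the Gaussian case.

The first auxiliary result finds a high frequency in a function that is nonpositive on a halfspace but looks nonnegative when tested against squares.

\begin{proposition}\label{oneside}
There is an absolute constant $C_1\ge1$, independent of $K$, such that the following holds.
Let $b\in\Lin$ with $\|b\|\le1$, let $\Pi(D)\le\delta$, and let $F$ be a real function such that
\begin{enumerate}
\item $|F|\le L$ and $\E F\ge e^{-L^2}$;
\item $F\le0$ on $\{b<-L\}\setminus D$;
\item $\E[Fp^2]\ge-3\rho\|p\|^2$ for all polynomials $p$ of degree at most $k$.
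\end{enumerate}
Then $|\E[Fe^{itb}]|\ge Le^{-C_1LT}$ for some $t\in[T,2T]$.
\end{proposition}
\begin{proof}See Appendix \ref{appA}.\end{proof}

Fix $c_1:=10^{-8}$ and $K:=C_1/c_1$, so that
\begin{equation}\label{K}
c_1T^2=C_1LT\ge L^2 .
\end{equation}
From now on $L\ge L_0$, where $L_0$ is a sufficiently large absolute constant.

To {\it guess} an element of a set means to draw it uniformly at random.
To {\it estimate} an array of expectations means to take empirical means over $N$ fresh observations, with $Y$ in place of $\eta$.
Polynomials, and quadratic forms on them, are written in the orthonormal Walsh or Hermite basis.
An estimate is {\it accurate} if its Euclidean error is at most $\rho/4$.

Each array we estimate has at most $2(d+1)^{2k}$ entries.
Each entry is the mean of a variable bounded in modulus by $L|p_1p_2p_3|$, where the $p_i$ are polynomials of degree at most $k$ and norm at most $1$.
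By (\ref{hyper}), its second moment is at most $L^25^{3k}$.
Since $J\le e^{CL^2}$, Chebyshev's inequality shows that with $N=\lceil d^{CL^2}\rceil$ each estimate is accurate with probability at least $1-1/(8J)$, conditionally on the past.

The second auxiliary result locates a frequency vector.

\begin{proposition}\label{decode}
There is a randomized procedure {\sc Decode}, running in time $d^{CL^2}$, with the following property.
Its input is a complex function $G$ with $\|G\|\le1$.
It accesses $G$ through one estimate of a tensor $\E[Ge^{i\xi_0\cdot X}H_m]$ with $m\le k$, assumed to be accurate with probability at least $1/2$.
For every fixed $\xi\in\mathbb R^d$ such that
$$
|\xi|\le2T,\qquad|\E[Ge^{i\xi\cdot X}]|\ge e^{-c_1T^2},
$$
its output $\hat\xi$ satisfies $|\hat\xi-\xi|\le T/4$ with probability at least $q^{-CL^2}$.
\end{proposition}
\begin{proof}See Appendix \ref{appB}.\end{proof}

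The algorithm is given in Table \ref{alg}.
The constant $C_2$ there is that of Proposition \ref{refine}.

\begin{table}[t]
\centering
\fbox{\begin{minipage}{0.94\textwidth}\small
{\bf Procedure} {\sc Refine}$(a_0)$
\begin{enumerate}
\item For $j=0,\dots,J-1$:
\begin{itemize}
\item Put $A_j:=\{|a_j|\le L\}$ and $A_j^\pm:=\{0<\pm a_j\le L\}$.
\item Estimate the two quadratic forms $p\mapsto\E[\eta a_jI_{A_j^\pm}p^2]$, $\deg p\le k$.
\item If one of the estimated forms is at most $-2\rho$ at some $p$ with $\|p\|=1$, put $W_j:=I_{A_j^\pm}p^2$ for that sign and that $p$. Otherwise put $W_j:=I_{A_j}$.
\item Compute an estimate $\hat g_j$ of $\Proj(\eta W_j)$ and put $a_{j+1}:=a_j+\mu\hat g_j$.
\end{itemize}
\item Guess $j\in\{0,\dots,J-1\}$. Write $a,A,A^\pm$ for $a_j,A_j,A_j^\pm$, and put $\omega:=\hat g_j/\|\hat g_j\|$ (with $0/0:=0$). Add $a$ to the list $\mathcal G$.
\item Guess $G$ among the four functions
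$$
\eta aI_{A^+}/L,\qquad\eta aI_{A^-}/L,\qquad\eta\,\omega I_Ae^{iTa},\qquad I_Ae^{iTa},
$$
and put $\hat\xi:=\text{\sc Decode}(G)$.
\item Guess $\hat t\in[T,2T]$ and $\hat b_0\in[-1,1]$. Return $a+\hat b_0+\hat\xi\cdot x/\hat t$.
\end{enumerate}
{\bf Algorithm 1} (input: accuracy $\eps$, confidence $\alpha$, parameter $L$)
\begin{enumerate}
\item Start with an empty list $\mathcal G$ and perform $\lceil q^{C_2L^2M}\log(2/\alpha)\rceil$ independent runs. In each run, set $a:=0$, repeat $a:=2\,\text{\sc Refine}(a)$ exactly $M$ times, and add the final $a$ to $\mathcal G$.
\item Draw $\lceil8\eps^{-2}\log(4\,\#\mathcal G/\alpha)\rceil$ fresh observations. Output $\hat f=\sign a$, where $a\in\mathcal G$ has the smallest empirical risk.
\end{enumerate}
\end{minipage}}
\caption{The learning algorithm}\label{alg}
\end{table}

\begin{definition}\label{adm}
We call $L\ge L_0$ admissible for $\eps\in(0,1/3]$ if $\eps\ge e^{-L^2/4}$ and at least one of the following holds:
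$$
{\rm(a)}\ \ \kappa(\eps/4)\ge e^{-L^2/4};\qquad\qquad
{\rm(b)}\ \ \Pi\big(|\eta|<e^{-L^2/4}\big)\le\eps/20 .
$$
\end{definition}

For admissible $L$ we have
\begin{equation}\label{tail}
4e^{-L^2/2}+\delta\le\eps/4 .
\end{equation}
The next proposition describes one iteration.

\begin{proposition}\label{refine}
Let Assumption \ref{bayes} hold and let $L$ be admissible.
Suppose that $s\in\Lin$ satisfies $\eta s\ge0$ outside a set $D$ with $\Pi(D)\le\delta$, and that $\|s-a_0\|\le1$.
Then, with probability at least $q^{-C_2L^2}$, {\sc Refine}$(a_0)$ either adds to $\mathcal G$ a function of excess risk at most $\eps/2$, or returns $a'$ with $\|s-a'\|\le1/2$.
Here $C_2$ is an absolute constant.
\end{proposition}
\begin{proof}
With probability at least $1/2$, all estimates in line 1 are accurate.
We work on this event.

{\it Step 1: the updates eventually stop making progress.}
Suppose that $\|s-a_j\|\le1$.
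By (\ref{hyper}), $\|W_j\|\le3^k$ and $\|s-a_j\|_4\le2$.
The weight $W_j$ vanishes outside $A_j$, and $|s|\le L+|s-a_j|$ on $A_j$.
H\"older's inequality gives
\begin{equation}\label{viol}
\E[I_DW_j|s|]\le\delta^{1/4}3^k(L+2)\le\rho/2 .
\end{equation}
Suppose also that
\begin{equation}\label{progress}
\E[\eta W_j(s-a_j)]\ge\rho/2 .
\end{equation}
Then $\E[\hat g_j(s-a_j)]\ge\rho/4$ and $\|\hat g_j\|\le2\cdot3^k$, so
$$
\|s-a_{j+1}\|^2\le\|s-a_j\|^2-\mu\rho/2+4\mu^29^k=\|s-a_j\|^2-\mu\rho/4 .
$$
Since $J\mu\rho/4>1$, there is a first $j<J$ at which (\ref{progress}) fails.
With probability $1/J$ this index is guessed in line 2.
Assume so, and put $b:=s-a$.
Then $\|b\|\le1$.

If $W_j$ had been of the form $I_{A^\pm}p^2$, we would have $\E[\eta W_ja]\le-\rho$.
By (\ref{viol}), $\E[\eta W_js]\ge-\rho/2$, so (\ref{progress}) would hold.
Hence the search for $p$ failed and $W_j=I_A$.
With $F_\pm:=\eta aI_{A^\pm}$, we obtain
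\begin{align}
&\E[F_\pm p^2]\ge-3\rho\|p\|^2\quad\text{whenever }\deg p\le k,\label{psd}\\
&\E[\eta sI_A]<\E F_++\E F_-+\rho/2 .\label{stall}
\end{align}

Outside $A\cup\{|b|\ge L\}\cup D$, the functions $a$ and $s$ have the same strict sign and $\eta s\ge0$.
By (\ref{subg}) and (\ref{tail}), $\mathcal E(a)\le\E[|\eta|I_A]+\eps/4$.
The first alternative of the proposition therefore holds unless
\begin{equation}\label{mass}
\E[|\eta|I_A]\ge\eps/4,
\end{equation}
which we now assume.

{\it Step 2: there is a high frequency.}
We claim that one of the four functions $G$ in line 3 satisfies
\begin{equation}\label{freq}
|\E[Ge^{itb}]|\ge e^{-c_1T^2}\quad\text{for some }t\in[T,2T].
\end{equation}
Note that all four have norm at most $1$.

On $A^+$, the inequality $b<-L$ implies $s<0$.
So $F_+\le0$ on $\{b<-L\}\setminus D$.
Likewise $F_-\le0$ on $\{-b<-L\}\setminus D$.
If $\E F_+\ge e^{-L^2}$ or $\E F_-\ge e^{-L^2}$, then (\ref{psd}) allows us to apply Proposition \ref{oneside} to $(F_+,b)$ or to $(F_-,-b)$.
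Because $F_-$ is real, changing the sign of $b$ does not change $|\E[F_-e^{itb}]|$.
By (\ref{K}), we get (\ref{freq}) for $G=F_+/L$ or $G=F_-/L$.

Otherwise, (\ref{stall}) and (\ref{viol}) give
\begin{equation}\label{thin}
\E[|\eta s|I_A]\le2e^{-L^2}+3\rho/2\le4e^{-L^2}.
\end{equation}
In words, $|\eta|I_A$ is concentrated where $s$ is almost zero.
We treat the two cases of Definition \ref{adm} in turn.

In case (a), apply Proposition \ref{margin} with $\varphi=|\eta|I_A$.
By (\ref{mass}), $\|\Proj(\eta I_A)\|\ge e^{-L^2/4}$.
Since $\hat g_j$ is an accurate estimate of this projection,
$$
\E[\eta\omega I_A]\ge e^{-L^2/4}-\rho/2\ge\tfrac12e^{-L^2/4}.
$$
Using the Cauchy--Schwarz inequality, the bound $|e^{iy}-1|^2\le2|y|$ and (\ref{thin}), we find
$$
\big|\E[\eta\omega I_A(e^{iTs}-1)]\big|\le\big(2T\,\E[|\eta s|I_A]\big)^{1/2}\le\sqrt{8T}\,e^{-L^2/2}\le\tfrac14e^{-L^2/4}.
$$
So $G=\eta\omega I_Ae^{iTa}$ satisfies $|\E[Ge^{iTb}]|\ge\frac14e^{-L^2/4}$.

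In case (b), split $A$ according to whether $|\eta|<e^{-L^2/4}$.
By (\ref{thin}),
$$
\E[I_A|e^{iTs}-1|]\le\frac{\eps}{10}+Te^{L^2/4}\cdot4e^{-L^2}\le\frac{3\eps}{20}.
$$
Since $\Pi(A)\ge\eps/4$ by (\ref{mass}), the function $G=I_Ae^{iTa}$ satisfies $|\E[Ge^{iTb}]|\ge\eps/10$.

Both lower bounds exceed $e^{-L^2}$, so (\ref{freq}) follows from (\ref{K}).

{\it Step 3: decoding.}
The right $G$ is guessed with probability at least $1/4$.
Write $b=b_0+v\cdot x$ and apply Proposition \ref{decode} with $\xi=tv$.
With probability at least $q^{-CL^2}$ we have $|\hat\xi-tv|\le T/4$.
With probability at least $1/200$, line 4 gives $|\hat t-t|\le T/10$ and $|\hat b_0-b_0|\le1/10$.
In that case
$$
\|s-a'\|\le|\hat b_0-b_0|+\frac{|\hat\xi-tv|}{\hat t}+\frac{|t-\hat t|}{\hat t}\,|v|\le\frac1{10}+\frac14+\frac1{10}<\frac12 .
$$
Multiplying the conditional probabilities and using $J\le e^{CL^2}$ completes the proof.
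\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{upper}
Let Assumption \ref{bayes} hold, and let $\eps\in(0,1/3]$ and $\alpha\in(0,1/2)$.
If $L$ is admissible, then with probability at least $1-\alpha$ Algorithm 1 returns a halfspace $\hat f$ with
$$
R(\hat f)-R^*\le\eps .
$$
An admissible $L$ can be chosen so that the running time and the number of observations are at most $\log^2(2/\alpha)$ times
\begin{enumerate}
\item[(i)] $d^{\,C\log^{12}(1/\eps)}$ on the cube;
\item[(ii)] $d^{\,C\log^4(1/(h\eps))}$ on the cube, given $h\in(0,1]$ with $\Pi(|\eta|<h)\le\eps/20$;
\item[(iii)] $(d/\eps)^{C\log(1/\eps)}$ for Gaussian design.
\end{enumerate}
\end{theorem}

\noindent{\bf Remarks.}
\begin{enumerate}
\item Part (ii) covers Massart's condition.
It covers (\ref{tsy}) with $h=\min\{1,(\eps/(20B))^{1/\gamma}\}$.
For fixed noise parameters the time is $d^{O(\log^4(1/\eps))}$ in both cases.
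\item Parts (i) and (iii) extend to any unknown design $\Pi'$ with $d\Pi'/d\Pi\le\Lambda$, with $\eps/\Lambda$ in place of $\eps$ in the time bound.
Indeed, $\eta':=\Lambda^{-1}\eta\,d\Pi'/d\Pi$ satisfies Assumption \ref{bayes}.
Its integrals against $\Pi$ are estimated by using $Y/\Lambda$ in place of $Y$, with the same second moment bounds.
Excess risks under $(\Pi',\eta)$ are $\Lambda$ times those under $(\Pi,\eta')$.
The fourth function in line 3 is not needed in case (a).
\end{enumerate}

\begin{proof}
Let $\ell$ be given by Proposition \ref{margin} for $f^*$ and the $\delta$ of (\ref{param}).
Put $D:=\{f^*\ell<\kappa(\delta)\}$.
Then $\Pi(D)\le\delta$, and $\eta\ell\ge0$ outside $D$.

Consider one run, and let $a^{(r)}$ be the value of $a$ after $r$ iterations.
The inequality
\begin{equation}\label{inv}
\|2^r\ell-a^{(r)}\|\le1
\end{equation}
holds for $r=0$.
Suppose it holds for some $r$, and apply Proposition \ref{refine} with $s=2^r\ell$.
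With conditional probability at least $q^{-C_2L^2}$, either a function of excess risk at most $\eps/2$ enters $\mathcal G$, or (\ref{inv}) holds for $r+1$.

Suppose that (\ref{inv}) holds for $r=M$.
Outside $D$ we have $2^Mf^*\ell\ge L$.
Hence $\sign a^{(M)}=f^*$ outside $D\cup\{|2^M\ell-a^{(M)}|\ge L\}$, and $\mathcal E(a^{(M)})\le\eps/4$ by (\ref{subg}) and (\ref{tail}).

Each run thus adds a function of excess risk at most $\eps/2$ to $\mathcal G$ with probability at least $q^{-C_2L^2M}$.
Some run does so with probability at least $1-\alpha/2$.
By Hoeffding's inequality and the union bound, with probability at least $1-\alpha/2$ all empirical risks in the last step are within $\eps/4$ of the true risks.
This proves the risk bound.

It remains to bound the running time.
A call of {\sc Refine} makes $J\le e^{CL^2}$ updates, each of cost $d^{CL^2}$, and one call of {\sc Decode}.
Since $\eps^{-2}\le e^{L^2/2}$, the total cost including validation is at most
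$$
q^{CL^2M}d^{CL^2}\log^2(2/\alpha).
$$
We have $\log(1/\delta)\le CL^2$.
On the cube this gives $M\le CL^6$, so the cost is at most $d^{CL^8}\log^2(2/\alpha)$.
The choice $L^2=C\log^3(1/\eps)$ is admissible by (a), which proves (i).
The choice $L^2=C\log(1/(h\eps))$ is admissible by (b), which proves (ii).
In the Gaussian case $M\le CL^2$, so the cost is at most $2^{CL^4}d^{CL^2}\log^2(2/\alpha)$.
Here $L^2=C\log(1/\eps)$ is admissible by (a), which proves (iii).
\end{proof}

\section{Conclusion and open problems}

When the Bayes classifier on the cube is a halfspace, its risk can be approached in quasi-polynomial time at every noise level.
Statistical query algorithms need quasi-polynomial time already under Massart's condition.
For Gaussian design and $d\ge1/\eps$, the upper bound and the statistical query lower bound have exponents of the same order.

Our bounds on the cube do not determine the power of the logarithm.
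Under Massart's condition the exponent of $d$ lies between $\log(1/\eps)$ and $\log^4(1/\eps)$.
The loss arises because each of the $M$ iterations guesses the large coordinates of a frequency vector.
The absolute constants are also far too large for practical use.
Two questions remain:
\begin{itemize}
\item Is time $(d/\eps)^{O(\log(1/\eps))}$ sufficient on the cube?
\item Is there a quasi-polynomial algorithm for every log-concave design?
\end{itemize}
The second would require a substitute for the expansion (\ref{wave}).

\appendix
\section{Proof of Proposition \ref{oneside}}\label{appA}

Put $Z:=-b-L$, so that $F\le0$ on $\{Z>0\}\setminus D$.

{\it Step 1: an exponential moment.}
Let $p:=\sum_{j\le k}(-Tb/2)^j/j!$.
By (\ref{hyper}), $\|b^j\|\le(2j)^{j/2}$.
Since $j!\ge(j/e)^j$ and $k\ge100T^2$,
$$
\|e^{-Tb/2}-p\|\le\sum_{j>k}\Big(\frac{eT}{\sqrt{2j}}\Big)^j\le2^{-k}.
$$
By (\ref{subg}), $\|e^{-Tb/2}\|\le\sqrt2\,e^{T^2/4}$.
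Therefore $\|p\|\le2e^{T^2/4}$ and $\|e^{-Tb}-p^2\|_1\le4e^{T^2/4}2^{-k}$.
Conditions 1 and 3, together with $T\ge2L\ge4$, give
$$
\E[Fe^{-Tb}]\ge-12\rho e^{T^2/2}-4Le^{T^2/4}2^{-k}\ge-1 .
$$
Hence $\E[Fe^{TZ}]=e^{-TL}\E[Fe^{-Tb}]\ge-1$.
On the other hand, condition 2 and (\ref{subg}) give
$$
\E[\max(F,0)e^{TZ}]\le L+L\sqrt\delta\,\|e^{-Tb}\|\le L+L\sqrt{2\delta}\,e^{T^2}\le2L .
$$
Since $|F|=2\max(F,0)-F$, we conclude that $\E[|F|e^{TZ}]\le5L$.

{\it Step 2: a bounded analytic function.}
By (\ref{subg}), $\E[|F|e^{-LZ}]\le2Le^{3L^2/2}$.
The function $x\mapsto\E[|F|e^{xZ}]$ is convex, so it is at most $e^{2L^2}$ on $[-L,T]$.
The function $\Phi(\zeta):=\E[Fe^{\zeta Z}]$ is entire.
Thus $U:=\log|\Phi|-2L^2$ is subharmonic, and
$$
U\le0\ \text{ on }\{-L\le\operatorname{Re}\zeta\le T\},\qquad U(0)\ge-3L^2 .
$$

{\it Step 3: the maximum principle.}
Consider the rectangle $-L\le x\le T/2$, $|y|\le T$, where $\zeta=x+iy$.
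The function
$$
v(x,y):=\frac{\sinh\big(\pi(x+L)/(2T)\big)\cos\big(\pi y/(2T)\big)}{\sinh(\pi/2)}
$$
is harmonic, lies in $[0,1]$ on the right side of the rectangle, and vanishes on the other three sides.
Also $v(0,0)\ge L/(2T)$.
Let $\zeta_1$ maximize $U$ on the right side.
Then $U\le U(\zeta_1)v$ on the boundary, and hence inside the rectangle.
Evaluating at the origin gives $U(\zeta_1)\ge-6LT$.

Now consider the strip $0<\operatorname{Re}\zeta<T$ and the segment $[iT,2iT]$ of its boundary.
The harmonic measure of this segment from any point $T/2+iy$ with $|y|\le T$ is at least an absolute constant $c\in(0,1)$, because the configuration is the same for all $T$ after scaling.
The two-constants theorem \cite[Section 4.3]{R} yields
$$
-6LT\le U(\zeta_1)\le c\max_{t\in[T,2T]}U(it).
$$
Put $C_1:=6/c$.
For a maximizing $t$ we obtain
$$
|\E[Fe^{itb}]|=|\Phi(it)|\ge e^{2L^2-C_1LT}\ge Le^{-C_1LT}.
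$$
This proves the proposition.\qed

\section{Proof of Proposition \ref{decode}}\label{appB}

We begin with a fact about tensors.
For a tensor $S$ and a vector $g$, let $S(g)$ be the contraction of the first index of $S$ with $g$.
Given a real tensor $S_0$ of order $m$ with $|S_0|=1$, draw independent standard Gaussian vectors $g_1,\dots,g_{m-1}$ and put
$$
S_j:=S_{j-1}(g_j)/|S_{j-1}(g_j)| .
$$
For $0\le j<m$, let $u_j$ be a top left singular vector of $S_j$, viewed as a $d\times d^{\,m-j-1}$ matrix.

\begin{proposition}\label{tensor}
Let $\theta:=10^{-4}$, and let $u$ be a unit vector with $|\langle S_0,u^{\otimes m}\rangle|\ge e^{-\theta m/4}$.
With probability at least $c^m$, some $u_j$ is within $1/50$ of $u$ or of $-u$.
\end{proposition}
\begin{proof}
Put $\phi_j:=|\langle S_j,u^{\otimes(m-j)}\rangle|$, and call $j$ good if $|S_j(u)|^2\ge1-\theta$.
If $j$ is good, the matrix $S_jS_j^\top$ has trace $1$ and top eigenvalue at least $1-\theta$.
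So $1-\theta\le(u\cdot u_j)^2+\theta$, which gives $\min_\pm|u_j\pm u|\le2\sqrt\theta=1/50$.

Suppose that $j<m-1$ is not good.
Write $g_{j+1}=\chi u+g'$, where $\chi$ is standard normal and independent of $g'\perp u$.
Then
$$
S_j(g_{j+1})=\chi S_j(u)+S_j(g').
$$
Given $S_j$, the mean of $|S_j(g')|^2$ is at most $1$, so $|S_j(g')|\le2$ with probability at least $3/4$.
Given also $g'$, with probability at least $\Pr(\chi\ge8/\theta)$ the following both hold: $|\chi|\ge8/\theta$, and the inner products of the two terms with $u^{\otimes(m-j-1)}$ do not have opposite signs.
When all this happens,
$$
\phi_{j+1}\ge\frac{|\chi|\phi_j}{|\chi|(1-\theta/2)+2}\ge\frac{\phi_j}{1-\theta/4}.
$$
With probability at least $c^m$, this inequality holds at every step before the first good index.
If on this event no index were good, we would also have $\phi_{m-1}\le1-\theta/2$.
Then $\phi_0\le(1-\theta/4)^m<e^{-\theta m/4}$, contrary to the assumption.
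\end{proof}

Put $c_0:=10^{-5}$.
The procedure {\sc Decode} is as follows.
\begin{enumerate}
\item In the Gaussian case put $\xi_0:=0$.
On the cube, guess $\lfloor4T^2/c_0^2\rfloor$ vectors independently from $\{0,\pm e_1,\dots,\pm e_d\}$, and let $\xi_0$ be $c_0$ times their sum.
\item Guess $m\in\{1,\dots,k\}$ and estimate $\Theta_m:=\E[Ge^{i\xi_0\cdot X}H_m]$.
Guess the real or the imaginary part of the estimate, and normalize it to get $S_0$.
If it vanishes, take any unit tensor.
\item Compute $u_0,\dots,u_{m-1}$.
Guess $j\in\{0,\dots,m-1\}$ and $y\in[-4T,4T]$, and return $\hat\xi:=\xi_0+yu_j$.
\end{enumerate}
It runs in time $d^{CL^2}$.
Now fix $\xi$ as in Proposition \ref{decode}.

{\it Step 1: removing large coordinates.}
On the cube, round each coordinate of $\xi/c_0$ towards zero.
The resulting integer vector has $\ell_1$ norm at most its squared Euclidean norm, hence at most $4T^2/c_0^2$.
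It therefore equals $\xi_0/c_0$ with probability at least $(2d+1)^{-4T^2/c_0^2}\ge d^{-CL^2}$.
Assume this, and put $\xi':=\xi-\xi_0$.
Then $|\xi'|\le2T$ and $\max_j|\xi'_j|\le c_0$.
In the Gaussian case put $\xi':=\xi$.

Let $z$ correspond to $\xi'$ in (\ref{wave}), and let $\lambda:=|z|^2$.
For both designs,
\begin{equation}\label{z}
|\xi'|\le|z|\le3T,\qquad|z-\xi'|\le2c_0^2T,\qquad\beta(\xi')\le e^{-\lambda/2+c_1T^2}.
\end{equation}
This is immediate in the Gaussian case.
On the cube it follows from $|x|\le|\tan x|$ and $|\tan x-x|\le|x|^3$ for $|x|\le c_0$, together with
$$
\beta(\xi')=\prod_j(1+z_j^2)^{-1/2}\le\exp\Big(-\frac\lambda2+\frac14\sum_jz_j^4\Big),\qquad
\frac14\sum_jz_j^4\le c_0^2\lambda\le c_1T^2 .
$$
If $|z|\le T/10$, every $y$ with $|y|\le T/20$ gives $|\hat\xi-\xi|\le T/4$, and we are done.
So assume that $T^2/100<\lambda\le9T^2$, and put $u:=z/|z|$.

{\it Step 2: a tensor of high order correlates with $u$.}
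Let $\pi_m:=e^{-\lambda}\lambda^m/m!$.
The hypothesis on $\xi$, with (\ref{wave}) and (\ref{z}), gives
$$
e^{-2c_1T^2}\le\sum_{m\ge0}\sqrt{\pi_m}\;|\langle\Theta_m,u^{\otimes m}\rangle| .
$$
By (\ref{bessel}), each inner product has modulus at most $1$.
The Poisson tail bound $\sum_{m\le\lambda/2}\pi_m\le e^{-\lambda/8}$ and the Cauchy--Schwarz inequality show that the terms with $m\le\lambda/2$ contribute at most $3Te^{-T^2/1600}$.
For $m>k$ we have $\pi_m\le(e\lambda/m)^m\le4^{-m}$, so these terms contribute at most $2^{-k}$.
As $L_0$ is large, there is $m$ with
$$
T^2/200<m\le k,\qquad|\langle\Theta_m,u^{\otimes m}\rangle|\ge\frac1{2k}e^{-2c_1T^2}.
$$
Suppose that this $m$ is guessed, that the estimate is accurate, and that the part with the larger inner product is chosen.
This has probability at least $1/(4k)$.
The chosen part has norm at most $2$, so
$$
|\langle S_0,u^{\otimes m}\rangle|\ge\frac1{16k}e^{-2c_1T^2}\ge e^{-3c_1T^2}\ge e^{-600c_1m}\ge e^{-\theta m/4}.
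$$

{\it Step 3: conclusion.}
By Proposition \ref{tensor}, with probability at least $c^m/m$ the guessed $u_j$ is within $1/50$ of $\pm u$.
With probability $1/80$, the number $y$ is within $T/20$ of $\pm|z|$, with the matching sign.
By (\ref{z}),
$$
|\hat\xi-\xi|\le|yu_j-z|+|z-\xi'|\le\frac T{20}+\frac{3T}{50}+2c_0^2T\le\frac T4 .
$$
Since $m\le k\le CL^2$, the product of all the conditional probabilities is at least $q^{-CL^2}$.\qed

\end{document}
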